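\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{A Perron--Frobenius theorem for the magnetic Laplacian\\
and the optimal magnetic rectangle}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the lowest Dirichlet eigenvalue of the Laplacian with a
homogeneous magnetic field is simple, with a nowhere vanishing eigenfunction,
on every bounded simply connected planar domain and for every field strength.
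The ground state is encoded in two positive functions solving a cooperative
elliptic system, and this makes the maximum principle available.
We draw three consequences, each valid for all field strengths.
First, the square is the unique minimiser among rectangles of given area,
as conjectured by Krej\v{c}i\v{r}\'{\i}k, and even among parallelograms;
the equilateral triangle is the unique minimiser among triangles.
Second, the eigenvalue is a strictly increasing function of the field strength.
Third, we obtain the optimal magnetic versions of the inequalities of Hersch
and Payne for convex domains. The method also covers the Pauli operator and
gives lower bounds for the magnetic $p$-Laplacian with variable fields.
\end{abstract}

\section{Introduction}

The aim of this paper is to give the spectral geometry of the magnetic
Laplacian a substitute for the positivity of the ground state.
Without a magnetic field, the first Dirichlet eigenfunction is positive and
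unique, and this is what makes supersolutions, reflections and shape
derivatives effective. With a field, the eigenfunctions are complex-valued,
the heat semigroup does not preserve positivity, and the lowest eigenvalue
can be degenerate. Erd\H{o}s' Faber--Krahn inequality~\cite{E96} is one of the
few sharp geometric results known at all field strengths.

For instance, Krej\v{c}i\v{r}\'{\i}k and Sannipoli~\cite{KS} have recently
proved bounds of P\'olya and Hersch--Protter type for the magnetic
$p$-Laplacian on convex domains. Even for $p=2$, these bounds are sharp along
thinning domains, where the field disappears from the leading order.
Whether the square is the optimal rectangle in a given field is a conjecture
of Krej\v{c}i\v{r}\'{\i}k~\cite{K}.

Throughout the paper, $\Omega\subset\R^2$ is a bounded simply connected domain.
No regularity of its boundary is assumed. Given a smooth potential
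$A:\R^2\to\R^2$ with field $B=\curl A=\partial_1A_2-\partial_2A_1$, we write
$\nabla_A=\nabla-iA$ and
\begin{equation}\label{Rayleigh}
 \lambda_p^B(\Omega)=\inf_{f\in C_c^\infty(\Omega)\setminus\{0\}}
 \frac{\int_\Omega|\nabla_Af|^p}{\int_\Omega|f|^p}\,,
 \qquad \lambda^B(\Omega)=\lambda_2^B(\Omega)\,.
\end{equation}
We are mainly concerned with $p=2$. An eigenfunction associated with the lowest
eigenvalue is called a ground state. Our first main result is the following.

\begin{theorem}\label{thm:PF}
Let $B$ be constant. For any bounded simply connected domain
$\Omega\subset\R^2$, the eigenvalue $\lambda^B(\Omega)$ is simple and the
ground state has no zero in~$\Omega$.
\end{theorem}

The topological hypothesis cannot be dropped. On an annulus with inner
radius~$r$, radial functions have energy at least $B^2r^2/4$ in the symmetric
gauge, whereas the lowest eigenvalue grows linearly in~$B$. The angular momentum
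of the ground state must therefore jump, and at a jump the eigenvalue is
degenerate. Simplicity was known for discs~\cite{E96}, for weak fields by
perturbation theory, and for strong fields on smooth domains under a
non-degeneracy condition~\cite{BLRS}. Even for the square, it appears as a
hypothesis in~\cite{K}.

Theorem~\ref{thm:PF} comes from a structure which is more useful than the
statement itself. By a \emph{positive pair} we mean a pair $F=(F_+,F_-)$ of
smooth strictly positive functions. We set
\begin{equation}\label{M}
 n=F_++F_-\,,\qquad
 M_\pm[F]=\frac1n\left(-\Delta F_\pm+\frac{|\nabla F_\pm|^2}{n}\right).
\end{equation}

\begin{theorem}\label{thm:system}
Let $B>0$ be constant, let $u$ be the ground state of $\Omega$ and
$\lambda=\lambda^B(\Omega)$. There is a function $\psi\in C(\overline\Omega)$
vanishing on $\partial\Omega$ such that
$\Im(\bar u\nabla_Au)=(-\partial_2\psi,\partial_1\psi)$, and
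\[
 0<\psi<\tfrac12|u|^2\qquad\text{in }\Omega\,.
\]
The functions $F_\pm=\frac12|u|^2\mp\psi$ form a positive pair solving
\begin{equation}\label{system}
 -\Delta F_\pm=(\lambda\mp B)(F_++F_-)-\frac{|\nabla F_\pm|^2}{F_++F_-}\,.
\end{equation}
Moreover, with the maximum taken over all positive pairs $G$ on $\Omega$,
\begin{equation}\label{Barta}
 \lambda^B(\Omega)=\max_G\,\inf_\Omega\,
 \min\big\{M_+[G]+B,\;M_-[G]-B\big\}\,.
\end{equation}
\end{theorem}

Since $\lambda>B$, the right-hand side of each equation in~\eqref{system} is
increasing in the other unknown, and it does not involve the gradient of that
unknown. The system is thus \emph{cooperative} and obeys a comparison principle.
It is also invariant under reflections, although these reverse the field.
Formula~\eqref{Barta} is a magnetic form of Barta's principle.

The closest precedent is the recent proof by Ammari and Qiu~\cite{AQ} of the
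Faber--Krahn inequality for the Dirac operator with infinite-mass boundary
conditions and no magnetic field. They use the stream function of the Dirac
current to obtain a ground-state representation with two weights, and they prove
simplicity and non-vanishing on smooth simply connected domains by deforming the
domain to a disc. Our $F_\pm$ are the magnetic counterparts of their weights.
What we add is that the weights solve a closed cooperative system. We construct
them directly from this system, and we use its comparison principle and its
supersolutions.

We now turn to the applications. Our second main result settles
\cite[Conj.~1]{K}, which was established there for weak fields.

\begin{theorem}\label{thm:polygons}
Let $B$ be constant.
\begin{enumerate}
\item[\rm(i)] Among rectangles of a given area, $\lambda^B$ is a strictly
increasing function of the ratio of the longer side to the shorter one.
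\item[\rm(ii)] Among parallelograms of a given area, the square is the unique
minimiser of $\lambda^B$.
\item[\rm(iii)] Among triangles of a given area, the equilateral triangle is the
unique minimiser of $\lambda^B$.
\end{enumerate}
Statements {\rm(ii)} and {\rm(iii)} remain true if the perimeter is fixed
instead of the area.
\end{theorem}

For $B=0$ these are classical results of P\'olya and Szeg\H{o}~\cite{PS}, proved
by Steiner symmetrisation. We do not symmetrise. Instead, we find the sign of the
shape derivative by reflections, as Fragal\`a and Velichkov~\cite{FV} did for
triangles without a field.

The next theorem concerns the dependence on the field.

\begin{theorem}\label{thm:field}
Let $\Omega\subset\R^2$ be a bounded simply connected domain.
\begin{enumerate}
\item[\rm(i)] For constant fields, $\lambda^B(\Omega)$ is a real-analytic
function of $B$ and a concave function of $B^2$, and
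\[
 0<\frac{d}{dB}\lambda^B(\Omega)<1\qquad\text{for every } B>0\,.
\]
\item[\rm(ii)] Let $B_0>0$ be constant and let $B$ be any smooth field.
If $B\ge B_0$ in $\Omega$, then $\lambda^B(\Omega)\ge\lambda^{B_0}(\Omega)$.
If $|B|\le B_0$ in $\Omega$, then $\lambda^B(\Omega)\le\lambda^{B_0}(\Omega)$.
\end{enumerate}
\end{theorem}

Monotonicity in the field, known as strong diamagnetism, fails for general
magnetic Schr\"odinger operators~\cite{E97}. It is usually derived for large
fields from asymptotic expansions~\cite{FH}. Comparison results in the whole
plane can be found in~\cite{E97,LT,LRW}.

Let us next consider convex domains, with area $|\Omega|$, perimeter $P(\Omega)$
and inradius $R_\Omega$. Let $\tau$ be the torsion function, defined by
$-\Delta\tau=1$ in $\Omega$ and $\tau=0$ on $\partial\Omega$, and put
$r_\Omega=\sqrt{2\max\tau}$. Denote by $\Lambda^B(r)$ the lowest Dirichlet
eigenvalue of $-d^2/dz^2+B^2z^2$ on $(-r,r)$.

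\begin{theorem}\label{thm:Hersch}
Let $B$ be constant. For any bounded convex domain $\Omega\subset\R^2$,
\begin{equation}\label{Hersch}
 \lambda^B(\Omega)\ge\Lambda^B(r_\Omega)\ge\Lambda^B(R_\Omega)
 \ge\Lambda^B\!\left(\frac{2|\Omega|}{P(\Omega)}\right).
\end{equation}
Each of the three lower bounds is optimal for every $B$ and every prescribed
value of the geometric quantity it contains.
\end{theorem}

For $B=0$, the first two bounds are due to Payne~\cite{P81} and
Hersch~\cite{He}. The third improves the lower bound of~\cite{KS} for $p=2$,
which has $\Lambda^0$ in place of $\Lambda^B$. Earlier field-dependent lower
bounds were given in~\cite{EKP,HS}.

The method is not limited to constant fields or to $p=2$. Consider the lowest
eigenvalue of the Dirichlet Pauli operator $-\nabla_A^2-B$,
\[
 \mu^B(\Omega)=\min_{f\in H_0^1(\Omega)\setminus\{0\}}
 \frac{\int_\Omega\big(|\nabla_Af|^2-B|f|^2\big)}{\int_\Omega|f|^2}\,.
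\]

\begin{prop}\label{prop:Pauli}
For every smooth field $B\ge0$, the eigenvalue $\mu^B(\Omega)$ is simple and its
eigenfunction has no zero in $\Omega$. If $0\le B_1\le B_2$, then
$\mu^{B_1}(\Omega)\ge\mu^{B_2}(\Omega)$.
\end{prop}

\begin{corollary}\label{cor:p}
Let $p\ge2$, and let $B$ be a smooth field with $B\ge B_0$ for a constant
$B_0>0$. Then
\[
 \lambda_p^B(\Omega)\ge
 \left(\frac{4}{p^2}\,\lambda^{pB_0/2}(\Omega)\right)^{p/2}
 >\left(\frac{2B_0}{p}\right)^{p/2}.
\]
\end{corollary}

Exhausting the plane by discs, we see that the whole-plane bound
\cite[Thm.~1.1]{KS} holds for variable fields, with $\inf B$ in place of $|B|$.
This answers the third open problem of~\cite{KS}.

Section~\ref{sec:pre} relates positive pairs to the magnetic equation and recalls
some standard facts. In Section~\ref{sec:ground} we construct the ground state
and prove Theorems~\ref{thm:PF}, \ref{thm:system} and~\ref{thm:field},
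Proposition~\ref{prop:Pauli} and Corollary~\ref{cor:p}.
Theorems~\ref{thm:polygons} and~\ref{thm:Hersch} are proved in
Section~\ref{sec:geo}. Open problems are listed in Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and the algebra of positive pairs}

For $X=(X_1,X_2)$ we write $X^\perp=(-X_2,X_1)$, so that
$\curl X^\perp=\dv X$ and $\dv X^\perp=-\curl X$. The components of $\nabla_A$
are denoted by $D_1,D_2$; they satisfy $[D_1,D_2]=-iB$. The current of a function
$f$ is $j_f=\Im(\bar f\,\nabla_Af)$. Standard linear elliptic theory~\cite{GT} is
used without further comment.

For a positive pair $F$ we put
\[
 \alpha_\pm=\frac{\nabla F_\pm}{n}\,,\qquad s_\pm=\frac{F_\pm}{n}\,,\qquad
 \theta=s_--s_+\in(-1,1)\,.
\]
Since $\nabla n/n=\alpha_++\alpha_-$ and $s_++s_-=1$, we have
\begin{equation}\label{algebra}
 M_\pm[F]=-\dv\alpha_\pm-\alpha_+\cdot\alpha_-\,,\qquad
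 \tfrac12\nabla\theta=\nabla s_-=-\nabla s_+=s_+\alpha_--s_-\alpha_+\,.
\end{equation}
Note also that $M_\pm[cF]=M_\pm[F]$ for every constant $c>0$.

\begin{lemma}\label{lem:lift}
Let $\omega$ be a simply connected domain and $E$ a real function. Let $F$ be a
positive pair on $\omega$ with $M_\pm[F]=E\mp B$. Then there is a smooth function
$u$ on $\omega$ such that
\begin{equation}\label{lift}
 -\nabla_A^2u=Eu\,,\qquad |u|^2=F_++F_-\,,\qquad
 \nabla F_\pm=\tfrac12\nabla|u|^2\pm j_u^\perp\,.
\end{equation}
Moreover, $\rho=|u|$ and $W=j_u^\perp/\rho^2$ satisfy
\begin{equation}\label{hydro}
 \dv W=B\,,\qquad -\Delta\rho=(E-|W|^2)\rho\,,\qquad
 |\nabla_Au|^2=|\nabla\rho|^2+\rho^2|W|^2\,.
\end{equation}
\end{lemma}

\begin{proof}
Set $\rho=\sqrt n$, $Y=\frac12(\alpha_++\alpha_-)=\nabla\log\rho$ and
$W=\frac12(\alpha_+-\alpha_-)$. By~\eqref{algebra},
\[
 M_\pm[F]=-\dv Y-|Y|^2+|W|^2\mp\dv W\,.
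\]
Hence $\dv W=B$ and $\dv Y+|Y|^2-|W|^2=-E$. The field $V=-W^\perp$ satisfies
$\curl(V+A)=0$, so $V+A=\nabla\phi$ for a real function $\phi$ on $\omega$.
For $u=\rho e^{i\phi}$ we get $\nabla_Au=(Y+iV)u$ and
\[
 \nabla_A^2u=\big(\dv Y+|Y|^2-|V|^2+i\,n^{-1}\dv(nV)\big)u\,.
\]
As $nW=\frac12\nabla(F_+-F_-)$ is a gradient, $\dv(nV)=0$. Finally,
$j_u^\perp=nV^\perp=nW$ and $\nabla F_\pm=n(Y\pm W)$. All the claims follow.
\end{proof}

\subsection{Symmetries and the Pauli form}

By gauge invariance, $\lambda_p^B$ and $\mu^B$ depend on $A$ only through $B$.
Complex conjugation gives $\lambda^B=\lambda^{-B}$. For constant fields we may
therefore assume $B\ge0$, and $\lambda^B$ is invariant under all isometries of
the plane.

For $f\in H_0^1(\Omega)$, an integration by parts yields
\[
 \int_\Omega\big(|\nabla_Af|^2-B|f|^2\big)=\int_\Omega|(D_1+iD_2)f|^2\,.
\]
Choose $\chi$ with $(\partial_1+i\partial_2)\chi=i(A_1+iA_2)$ in a disc
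containing $\overline\Omega$. If the right-hand side above vanishes, then
$e^{-\chi}f$, extended by zero, is holomorphic and compactly supported in the
disc, so $f=0$. Consequently,
\begin{equation}\label{mupos}
 \mu^B(\Omega)>0\,.
\end{equation}
For a constant field $B\ge0$, this says that
$\lambda^B(\Omega)=B+\mu^B(\Omega)>B$.

\subsection{The torsion function}\label{sec:torsion}

Bounded simply connected planar domains are regular for the Dirichlet problem.
Thus $\tau$ is continuous on $\overline\Omega$ and vanishes on $\partial\Omega$.
We fix regular values $\varepsilon_k\downarrow0$ of $\tau$ and put
\[
 \Omega_k=\{\tau>\varepsilon_k\}\Subset\Omega\,.
\]
Each $\Omega_k$ has finitely many components, and they are smooth. They are also
simply connected: the interior of a Jordan curve in $\Omega_k$ lies in $\Omega$,
and hence in $\Omega_k$ by the minimum principle.

If $\Omega$ is convex, Payne's gradient estimate (see~\cite{P68}
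or~\cite[Ch.~6]{Sp}) states that
\begin{equation}\label{Payne}
 |\nabla\tau|^2\le2(\max\tau-\tau)\qquad\text{in }\Omega\,.
\end{equation}
It passes from smooth convex domains to general ones by interior approximation.

\section{The ground state}\label{sec:ground}

We do not start from a ground state and try to exclude its zeros. Instead, we
build a positive solution of the system and lift it by Lemma~\ref{lem:lift}. An
identity of Picone type then shows that every ground state is a multiple of the
lifted function.

\subsection{A Picone-type identity}

Let $p\ge2$ and $f\in C_c^\infty(\Omega)$. On the set $\{f\ne0\}$, define real
vector fields $y$ and $w$ by
\[
 y=\frac p2\,\nabla\log|f|\,,\qquad w=\frac p2\,\frac{j_f^\perp}{|f|^2}\,.
\]
Writing $f$ locally in polar form, one finds
\begin{equation}\label{yw}
 \nabla|f|^p=2|f|^py\,,\qquad \dv w=\frac p2B\,,\qquad
 |f|^p\big(|y|^2+|w|^2\big)=\frac{p^2}{4}|f|^{p-2}|\nabla_Af|^2\,.
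\end{equation}

\begin{lemma}\label{lem:Picone}
For any smooth field $B$ and any positive pair $F$ on $\Omega$,
\begin{multline}\label{Picone}
 \frac{p^2}{4}\int_\Omega|f|^{p-2}|\nabla_Af|^2
 =\int_\Omega\Big[s_-\Big(M_+[F]+\frac p2B\Big)
   +s_+\Big(M_-[F]-\frac p2B\Big)\Big]|f|^p\\
 +\int_{\{f\neq0\}}\Big[s_-|y+w-\alpha_+|^2+s_+|y-w-\alpha_-|^2\Big]|f|^p\,.
\end{multline}
\end{lemma}

\begin{proof}
Put $X=s_-\alpha_++s_+\alpha_-$ and $Z=s_-|\alpha_+|^2+s_+|\alpha_-|^2$.
By~\eqref{algebra},
$\nabla s_-\cdot(\alpha_+-\alpha_-)=\alpha_+\cdot\alpha_--Z$, and therefore
\[
 \dv X=-s_-M_+[F]-s_+M_-[F]-Z\,.
\]
On $\{f\ne0\}$, formulae \eqref{algebra} and~\eqref{yw} give
\begin{align*}
 s_-|y+w-\alpha_+|^2+s_+|y-w-\alpha_-|^2
 &=|y|^2+|w|^2-2y\cdot(X-\theta w)+w\cdot\nabla\theta+Z\,,\\
 |f|^{-p}\dv\big(|f|^p(X-\theta w)\big)
 &=2y\cdot(X-\theta w)+\dv X-w\cdot\nabla\theta-\frac p2\theta B\,.
\end{align*}
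The sum of the right-hand sides is
$|y|^2+|w|^2-s_-M_+[F]-s_+M_-[F]-\frac p2\theta B$.

The map $\zeta\mapsto|\zeta|^{p-2}\bar\zeta$ is of class $C^1$. Hence the field
$|f|^p(X-\theta w)$, extended by zero, belongs to $C_c^1(\Omega)$. Its divergence
vanishes almost everywhere on $\{f=0\}$, and so does $\nabla_Af$. It remains to
multiply the sum of the two identities by $|f|^p$ and integrate.
\end{proof}

\subsection{A regularised problem}

The system is singular where $n$ vanishes. We therefore solve it first with
positive boundary values, below the bottom of the spectrum.

We shall use the following classical estimate of Amann and Crandall~\cite{AC}.
Let $\omega$ be a smooth bounded planar domain and $q>2$. If a real function
$v\in W^{2,q}(\omega)$ vanishes on $\partial\omega$ and satisfies
\begin{equation}\label{AC}
 |v|\le C\,,\qquad |\Delta v|\le C\big(1+|\nabla v|^2\big)\,,
\end{equation}
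then $\|v\|_{W^{2,q}}$ is bounded in terms of $C$, $q$ and $\omega$ only.

\begin{prop}\label{prop:reg}
Let $\omega$ be a smooth bounded simply connected domain, $B\ge0$ a smooth field
and $0\le m<\mu^B(\omega)$. There is a pair
$F\in C^\infty(\overline\omega)^2$ such that
\[
 F_\pm\ge\tfrac12\,,\quad M_+[F]=m\,,\quad M_-[F]=m+2B\quad\text{in }\omega\,,
 \qquad F_\pm=\tfrac12\quad\text{on }\partial\omega\,.
\]
\end{prop}

\begin{proof}
For $t=(t_1,t_2,t_3)\in[0,1]^3$, set $c_+=t_3m$ and $c_-=t_3m+2t_2B$. Given
$F\in C^1(\overline\omega)^2$, let $N=\max\{F_++F_-,1\}$, and let $K_t(F)=G$ be
the solution of
\[
 -\Delta G_\pm=c_\pm N-t_1\frac{|\nabla F_\pm|^2}{N}\quad\text{in }\omega\,,
 \qquad G_\pm=\tfrac12\quad\text{on }\partial\omega\,.
\]
The map $(t,F)\mapsto K_t(F)\in C^1(\overline\omega)^2$ is continuous and
compact, and $K_{(0,0,0)}$ is constant. We move $t$ along the polygonal path
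\[
 (0,0,0)\to(1,0,0)\to(1,1,0)\to(1,1,1)\,.
\]
By the Leray--Schauder theorem, $K_{(1,1,1)}$ has a fixed point provided that
the fixed points along the path are uniformly bounded.

Let $F$ be such a fixed point. It is a classical solution of
$-\Delta F_\pm+t_1N^{-1}\nabla F_\pm\cdot\nabla F_\pm=c_\pm N\ge0$, so the
minimum principle gives $F_\pm\ge\frac12$. Thus $N=n$, and $F$ is smooth up to
the boundary. On the first segment of the path, $c_\pm=0$ and hence
$F_\pm\equiv\frac12$.

On the other two segments, $M_\pm[F]=E\mp t_2B$ with $E=t_3m+t_2B\ge0$. There we
also have
\[
 \mu^{t_2B}(\omega)-t_3m\ge\gamma
\]
with $\gamma>0$ independent of $t$. On the second segment this follows
from~\eqref{mupos} and continuity in $t_2$, and on the third from
$m<\mu^B(\omega)$. Let $u$ be given by Lemma~\ref{lem:lift} for the potential
$t_2A$. Then $\rho=|u|\ge1$, with equality on $\partial\omega$, and
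$-\Delta\rho\le E\rho$. Put $\xi=1-1/\rho\ge0$, so that $\xi u\in H_0^1(\omega)$
and $|\xi u|=\rho-1$. Testing the equation for $u$ with $\xi^2u$, we obtain
\begin{align*}
 \gamma\int_\omega(\rho-1)^2
 &\le\int_\omega\big(|\nabla_{t_2A}(\xi u)|^2-E|\xi u|^2\big)
 =\int_\omega\rho^2|\nabla\xi|^2\\
 &=\int_\omega\nabla\rho\cdot\nabla\xi\le\int_\omega E(\rho-1)\,.
\end{align*}
So $\rho$ is bounded in $L^2(\omega)$. Since
$\rho\le1+(-\Delta_\omega)^{-1}(E\rho)$, where $-\Delta_\omega$ is the Dirichlet
Laplacian, $\rho$ is bounded in $L^\infty(\omega)$ as well. Each of the two
functions $F_\pm-\frac12$ now satisfies~\eqref{AC} with a uniform constant. This
gives the required bound in $C^1(\overline\omega)$.
\end{proof}

The passage to the limit rests on a Harnack inequality.

\begin{lemma}\label{lem:Harnack}
Let $\omega$ be a smooth bounded simply connected domain, $K\subset\omega$ a
compact set, $B\ge0$ a smooth field and $m_0>0$. There is $c>0$ such that every
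positive pair on $\omega$ with $M_+[F]=m$, $M_-[F]=m+2B$ and $m_0\le m\le2m_0$
satisfies
\[
 \min_KF_\pm\ge c\,\max_K\,(F_++F_-)\,.
\]
\end{lemma}

\begin{proof}
For $h_\pm=\sqrt{F_\pm}$ one computes
\[
 -\Delta h_\pm=\frac{n\,M_\pm[F]}{2h_\pm}
 +\frac{|\nabla F_\pm|^2}{2h_\pm}\left(\frac1{2F_\pm}-\frac1n\right).
\]
The first term is at least $m_0\rho/2$, where $\rho=\sqrt n\ge h_\pm$. The second
is non-negative wherever $F_\pm\le F_\mp$. By Kato's inequality,
$h=\min\{h_+,h_-\}$ therefore satisfies $-\Delta h\ge m_0\rho/2$ in the sense of
distributions.

Let $K'\subset\omega$ be a compact neighbourhood of $K$. The Green function of
$\omega$ has a positive lower bound on $K\times K'$, and $h>0$. Hence
$\min_Kh\ge c_1\int_{K'}\rho$. On the other hand, $-\Delta\rho\le(m+B)\rho$
by~\eqref{hydro}, so the local bound for subsolutions gives
$\int_{K'}\rho\ge c_2\max_K\rho$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:PF} and~\ref{thm:system} and of
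Proposition~\ref{prop:Pauli}}\label{sec:limit}

Let $B\ge0$ be smooth and $\mu=\mu^B(\Omega)$. We argue by exhaustion, as in the
Allegretto--Piepenbrink theory of positive solutions. Choose $m_k\uparrow\mu$
with $\mu/2\le m_k<\mu$. By domain monotonicity, Proposition~\ref{prop:reg}
applies with $m=m_k$ to each component of the set $\Omega_k$ of
Section~\ref{sec:torsion}. Call $F^k$ the resulting pair on
$\overline{\Omega_k}$.

Fix $x_0\in\Omega$ and divide $F^k$ by $F_+^k(x_0)+F_-^k(x_0)$. Every compact
subset of $\Omega$ lies, together with $x_0$, in a single component of some
$\Omega_l$. By Lemma~\ref{lem:Harnack} on that component, the normalised pairs
are locally bounded above and away from zero, uniformly in large~$k$. Their lifts
$u_k$ are then locally bounded solutions of the linear equations
$-\nabla_A^2u_k=(m_k+B)u_k$, so all their derivatives are locally bounded.
By~\eqref{lift}, the same holds for the normalised pairs. A subsequence thus
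converges in $C^\infty_{\rm loc}(\Omega)$ to a positive pair $F$ on $\Omega$ with
\begin{equation}\label{limit}
 M_+[F]=\mu\,,\qquad M_-[F]=\mu+2B\,.
\end{equation}
Let $u$ be its lift. It has no zero in $\Omega$.

We apply Lemma~\ref{lem:Picone} with $p=2$. In the notation of the proof of
Lemma~\ref{lem:lift}, $\alpha_\pm=Y\pm W$, and on $\{f\ne0\}$
\[
 |y+w-\alpha_+|^2+|y-w-\alpha_-|^2=2|y-Y|^2+2|w-W|^2
 =2\,\frac{|\nabla(f/u)|^2}{|f/u|^2}\,.
\]
Hence
\begin{equation}\label{gsr}
 \int_\Omega\big(|\nabla_Af|^2-(B+\mu)|f|^2\big)
 \ge2\int_\Omega\min\{F_+,F_-\}\,\big|\nabla(f/u)\big|^2
\end{equation}
for $f\in C_c^\infty(\Omega)$. By Fatou's lemma, \eqref{gsr} extends to
$f\in H_0^1(\Omega)$. If $f$ is a ground state, the left-hand side vanishes, so
$f/u$ is constant. Thus $\mu$ is simple and $u$ is its eigenfunction. This proves
the first claim of Proposition~\ref{prop:Pauli} and, for constant $B$,
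Theorem~\ref{thm:PF}.

We now know that $\rho=|u|\in H_0^1(\Omega)$, and $-\Delta\rho\le C\rho$
by~\eqref{hydro}. Therefore $\rho\le C(-\Delta_\Omega)^{-1}\rho$. This shows
first that $\rho$ is bounded and then that $\rho\le C'\tau$. Since
$0<F_\pm<\rho^2$, the functions $u$, $F_\pm$ and $\psi=\frac12(F_--F_+)$ vanish
continuously on $\partial\Omega$. By \eqref{lift} and~\eqref{hydro},
\begin{equation}\label{psi}
 \nabla\psi=-j_u^\perp\,,\qquad -\dv\big(\rho^{-2}\nabla\psi\big)=B\,.
\end{equation}
If $B>0$ is constant, the minimum principle gives $\psi>0$, while $F_+>0$ means
$\psi<\frac12|u|^2$. Equivalently,
\begin{equation}\label{theta}
 0<\theta<1\,.
\end{equation}
In this case \eqref{limit} is the system~\eqref{system}. In~\eqref{Barta}, the
inequality ``$\ge$'' follows from Lemma~\ref{lem:Picone} with $p=2$, and $G=F$
gives equality. Theorem~\ref{thm:system} is proved.

Finally, let $0\le B_1\le B_2$. Lemma~\ref{lem:Picone}, applied to a potential
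$A$ of $B_1$ and to the pair~\eqref{limit} of $B_2$, yields
\[
 \int_\Omega\big(|\nabla_Af|^2-B_1|f|^2\big)\ge
 \int_\Omega\big(\mu^{B_2}(\Omega)+2s_+(B_2-B_1)\big)|f|^2\,.
\]
This completes the proof of Proposition~\ref{prop:Pauli}. \qed

\subsection{Dependence on the field, proof of Theorem~\ref{thm:field} and
Corollary~\ref{cor:p}}

Let $u$ be the $L^2$-normalised ground state for the constant field $B_0>0$, and
let $F$, $\theta$, $\rho$, $W$ be the associated quantities. For any smooth field
$B=\curl A$, Lemma~\ref{lem:Picone} gives
\begin{equation}\label{lower}
 \int_\Omega|\nabla_Af|^2\ge
 \int_\Omega\big(\lambda^{B_0}(\Omega)+\theta\,(B-B_0)\big)|f|^2\,,
 \qquad f\in H_0^1(\Omega)\,.
\end{equation}
In view of~\eqref{theta}, this proves the first half of~(ii).

Suppose next that $|B|\le\kappa B_0$ in $\Omega$, with a constant $\kappa\ge0$.
Since $\dv W=B_0$, every real $\varphi\in C_c^\infty(\Omega)$ satisfies
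\[
 \Big|\int_\Omega B\varphi\Big|\le\kappa B_0\int_\Omega|\varphi|
 =-\kappa\int_\Omega W\cdot\nabla|\varphi|
 \le\kappa\,\|\rho W\|_2\,\|\rho^{-1}\nabla\varphi\|_2\,.
\]
By the Riesz representation theorem, there is a vector field $\widetilde W$ with
$\dv\widetilde W=B$ in the sense of distributions and
$\|\rho\widetilde W\|_2\le\kappa\|\rho W\|_2$. As $\Omega$ is simply connected,
$A-\widetilde W^\perp=\nabla\phi$ with a real $\phi\in H^1_{\rm loc}(\Omega)$.
Using the compactly supported trial functions $(\rho-\varepsilon)_+e^{i\phi}$ and
letting $\varepsilon\to0$, we find
\begin{equation}\label{upper}
 \lambda^B(\Omega)\le\|\nabla\rho\|_2^2+\kappa^2\|\rho W\|_2^2\,.
\end{equation}
For $\kappa=1$, the right-hand side equals $\lambda^{B_0}(\Omega)$
by~\eqref{hydro}. This proves the second half of~(ii).

Now let $B$ be constant. With $\kappa=|B|/B_0$, inequality~\eqref{upper} bounds
$\lambda^B(\Omega)$ by an affine function of $B^2$, with equality at the
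arbitrary point $B_0^2$. This gives the concavity. By Theorem~\ref{thm:PF} and
analytic perturbation theory~\cite[Ch.~VII]{Ka}, the eigenvalue and a normalised
ground state $u_B$ depend analytically on $B$. Inserting $f=u_B$
in~\eqref{lower} and letting $B\to B_0$ from either side, we get
\[
 \frac{d}{dB}\lambda^B(\Omega)\Big|_{B=B_0}=\int_\Omega\theta\,|u|^2\in(0,1)\,.
\]
Theorem~\ref{thm:field} is proved.

For Corollary~\ref{cor:p}, apply Lemma~\ref{lem:Picone} to the pair of the
constant field $pB_0/2$. The first bracket in~\eqref{Picone} equals
$\lambda^{pB_0/2}(\Omega)+\frac p2\theta(B-B_0)$, with $\theta>0$. By H\"older's
inequality,
\[
 \lambda^{pB_0/2}(\Omega)\,\|f\|_p^p
 \le\frac{p^2}{4}\int_\Omega|f|^{p-2}|\nabla_Af|^2
 \le\frac{p^2}{4}\,\|f\|_p^{p-2}\,\|\nabla_Af\|_p^2\,.
\]
This is the first inequality of the corollary. The second follows
from~\eqref{mupos}. \qed

\section{Sharp geometric inequalities}\label{sec:geo}

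In this section $B\ge0$ is constant, $u$ is the $L^2$-normalised ground state of
$\Omega$, and $F$ is its pair, scaled so that $F_++F_-=|u|^2$.

\subsection{The reflection principle}

\begin{lemma}\label{lem:comparison}
Let $U$ be a bounded open set. Let $G$ and $H$ be pairs which are smooth in $U$,
continuous and positive on $\overline U$, and satisfy $M_\pm[G]=M_\pm[H]=c_\pm$
with constants $c_\pm\ge0$. If $G_\pm\le H_\pm$ on $\partial U$, then
$G_\pm\le H_\pm$ in $U$.
\end{lemma}

\begin{proof}
Suppose that $\kappa=\max_\pm\max_{\overline U}G_\pm/H_\pm>1$, and put
$\widetilde H=\kappa H$. For one of the two signs,
$v=\widetilde H_\pm-G_\pm\ge0$ vanishes at a point of $U$. Let $n\le\tilde n$ be
the sums of the components of $G$ and of $\widetilde H$. Then
\[
 -\Delta v=c_\pm(\tilde n-n)-\frac{|\nabla\widetilde H_\pm|^2}{\tilde n}
 +\frac{|\nabla G_\pm|^2}{n}
 \ge-\frac{\nabla\widetilde H_\pm+\nabla G_\pm}{n}\cdot\nabla v\,.
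\]
By the strong maximum principle, $v$ vanishes on a component of $U$. This is
impossible, because $v>0$ on $\partial U$.
\end{proof}

Let $\Pi$ be an open half-plane and $\sigma$ the reflection in $\partial\Pi$. We
say that $\Pi$ is \emph{admissible} if $\sigma(\Omega\cap\Pi)\subset\Omega$.

\begin{prop}\label{prop:reflection}
If $\Pi$ is admissible, then $F_\pm\le F_\pm\circ\sigma$ in $\Omega\cap\Pi$. In
particular, $|u|\le|u|\circ\sigma$ there.
\end{prop}

\begin{proof}
The maximum principle gives $\tau\le\tau\circ\sigma$ in $\Omega\cap\Pi$, so
$\sigma(\Omega_k\cap\Pi)\subset\Omega_k$. The pairs $F^k$ and $F^k\circ\sigma$ of
Section~\ref{sec:limit} solve the same system in $U=\Omega_k\cap\Pi$. They agree
on $\partial U\cap\partial\Pi$, and $F^k_\pm=\frac12\le F_\pm^k\circ\sigma$ on
the rest of $\partial U$. By Lemma~\ref{lem:comparison},
$F^k_\pm\le F_\pm^k\circ\sigma$ in $U$. It remains to normalise and let
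$k\to\infty$.
\end{proof}

If $\Omega$ is a convex polygon, then $u\in H^2(\Omega)$ (see~\cite{Gr}), and $u$
is smooth up to the boundary away from the vertices. We write
$g=|\partial_\nu u|^2$, where $\nu$ is the outward unit normal.

\begin{lemma}\label{lem:boundary}
Let $\Omega$ be a convex polygon and let $\Pi$ be admissible. Let $I\subset\Pi$
be an open segment such that $I$ and $\sigma(I)$ lie in $\partial\Omega$. Then
$g\le g\circ\sigma$ on $I$. If equality holds throughout $I$, then
$\sigma(\Omega)=\Omega$.
\end{lemma}

\begin{proof}
Choose coordinates with $I\subset\{x_2=0\}$ and $\Omega\subset\{x_2>0\}$, and the
gauge $A=(-Bx_2,0)$. Reflection and complex conjugation each reverse the field.
Hence the ground state of $\sigma(\Omega)$ in this gauge is
$v=e^{i\chi}\,\overline{u\circ\sigma}$ for some smooth real $\chi$, and its pair
is $F\circ\sigma$. The domains $\Omega$ and $\sigma(\Omega)$ coincide near each
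point of $I$.

On $I$ we have $u=0$, and the equation gives $\partial_2^2u=0$. Thus
$u=a(x_1)x_2+O(x_2^3)$ with $|a|^2=g$, and the first component of $j_u$ is
$\Im(\bar aa')x_2^2+O(x_2^3)$. Since $F_\pm=0$ on $I$, integrating~\eqref{lift}
in $x_2$ yields
\[
 F_\pm=\tfrac12|a|^2x_2^2\pm\tfrac13\Im(\bar aa')\,x_2^3+O(x_2^4)\,.
\]
The same expansion holds for $F_\pm\circ\sigma$, with $a$ replaced by
$b=\partial_2v|_I$, and $|b|^2=g\circ\sigma$.
Proposition~\ref{prop:reflection} gives $|a|\le|b|$.

Suppose that $|a|=|b|$ on $I$. Comparing the cubic terms for both signs, we get
$\Im(\bar aa')=\Im(\bar bb')$. By Holmgren's uniqueness theorem, $a\not\equiv0$.
On a subinterval where $a\ne0$, it follows that $b=e^{ic}a$ with a real constant
$c$. Then $v-e^{ic}u$ has zero Cauchy data on that subinterval. By Holmgren's
theorem and analyticity, it vanishes in the convex set
$\Omega\cap\sigma(\Omega)$. If $\sigma(\Omega)\ne\Omega$, then $\Omega$ contains
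a boundary point of $\sigma(\Omega)$. At this point $v$ vanishes, and hence so
does $u$, contrary to Theorem~\ref{thm:PF}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:polygons}}

We first derive Hadamard's formula in the form we need. Let $\Omega$ be a convex
polygon, $S$ a real $2\times2$ matrix with zero trace, and $X(x)=Sx$. Then
\begin{equation}\label{Hadamard}
 \frac{d}{dt}\lambda^B(e^{tS}\Omega)\Big|_{t=0}
 =-\int_{\partial\Omega}g\,X\cdot\nu\,.
\end{equation}
Indeed, the potential $A=\frac B2x^\perp$ satisfies $A(Lx)=L^{-T}A(x)$ whenever
$\det L=1$. So $\lambda^B(L\Omega)$ is the lowest eigenvalue of the form
$\int_\Omega|L^{-T}\nabla_Af|^2$ on $H_0^1(\Omega)$. In particular, it is
continuous in $L$. Being simple, it is differentiable along $L=e^{tS}$, and the
derivative at $t=0$ is $-\sum_{k,l}\int_\Omega T_{kl}\,\partial_kX_l$, where
\[
 T_{kl}=2\Re\big(\overline{D_ku}\,D_lu\big)
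 -\delta_{kl}\big(|\nabla_Au|^2-\lambda^B(\Omega)|u|^2\big)\in W^{1,1}(\Omega)\,.
\]
The eigenvalue equation and~\eqref{psi} give
\[
 \sum_k\partial_kT_{kl}=2\sum_k\Re\big(\overline{D_ku}\,[D_k,D_l]u\big)
 =2B\,\partial_l\psi\,.
\]
Moreover, $\int_\Omega X\cdot\nabla\psi=0$, because $\dv X=0$ and $\psi=0$ on
$\partial\Omega$. Since $T\nu=g\nu$ on $\partial\Omega$, the divergence theorem
yields~\eqref{Hadamard}.

\subsubsection*{Rectangles}

Let $\Omega=(0,a)\times(0,b)$ with $a>b$, and write $g_1(s)=g(s,0)$ and
$g_2(s)=g(0,s)$. By simplicity, $g$ has the symmetries of the rectangle. For
$X=(x_1,-x_2)$, the derivative~\eqref{Hadamard} therefore equals
\begin{equation}\label{rect}
 ab\left(\frac2a\int_0^{a/2}g_1-\frac2b\int_0^{b/2}g_2\right).
\end{equation}
The half-planes $\{x_1<c\}$ with $0<c\le a/2$ are admissible. By
Lemma~\ref{lem:boundary}, $g_1$ is non-decreasing on $(0,a/2)$. The half-plane
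$\{x_2>x_1\}$ is admissible too, and $\Omega$ is not symmetric with respect to
its boundary. Hence $g_2\le g_1$ and $g_2\not\equiv g_1$ on $(0,b/2)$.
Consequently,
\[
 \frac2a\int_0^{a/2}g_1\ge\frac2b\int_0^{b/2}g_1>\frac2b\int_0^{b/2}g_2\,.
\]
Thus \eqref{rect} is positive, which proves~(i).

\subsubsection*{Parallelograms}

Consider the parallelograms $Q_t=\{|x_1-tx_2|<a,\ |x_2|<b\}$, generated by the
shear $X=(x_2,0)$, and let $t>0$. On the horizontal sides, $X\cdot\nu=0$. On each
slanted side, $X\cdot\nu$ is affine, odd about the midpoint, and positive on the
half $I$ which ends at the acute vertex.

Let $\Pi\supset I$ be the half-plane bounded by the perpendicular bisector of
that side. In suitable orthonormal coordinates,
\[
 Q_t=\{0<y_2<h,\ |y_1+cy_2|<l\}\,,\qquad\Pi=\{y_1>0\}\,,
\]
with $c>0$. Since $|-y_1+cy_2|\le y_1+cy_2$ for $y_1,y_2>0$, the half-plane $\Pi$
is admissible, and $Q_t$ is not symmetric with respect to $\partial\Pi$. By
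Lemma~\ref{lem:boundary}, the contribution of this side to~\eqref{Hadamard} is
\begin{equation}\label{side}
 \int_I(g\circ\sigma-g)\,X\cdot\nu>0\,.
\end{equation}
Hence $\lambda^B(Q_t)>\lambda^B(Q_0)$ for $t>0$. Together with~(i), this
proves~(ii).

\subsubsection*{Triangles}

A triangle of diameter $d$ lies in a strip of width $2|\Omega|/d$. By the
diamagnetic inequality, $\lambda^B(\Omega)\ge\pi^2d^2/(4|\Omega|^2)$. Minimising
sequences of fixed area thus have bounded diameter, and by continuity a minimiser
exists.

Suppose that it is not equilateral. We can then label its vertices $0,v_1,v_2$
with $|v_1|>|v_2|$. Define $S$ by $Sv_1=v_1$ and $Sv_2=-v_2$. Then $X\cdot\nu=0$
on the two sides through the origin. On the third side, $X\cdot\nu$ is affine,
odd about the midpoint, and positive on the half $I$ which ends at $v_1$.

Let $\Pi=\{|x-v_1|<|x-v_2|\}$. Neither $0$ nor $v_2$ belongs to $\overline\Pi$.
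Hence $\Omega\cap\Pi$ is a triangle with one vertex at $v_1$ and two vertices on
$\partial\Pi$. Since $\sigma(v_1)=v_2$, the half-plane $\Pi$ is admissible by
convexity, and $\sigma(\Omega)\ne\Omega$. As in~\eqref{side}, the
derivative~\eqref{Hadamard} is positive. This contradicts minimality and
proves~(iii).

\medskip
Finally, let $\Omega$ be a parallelogram. The square with the same area fits
inside the square with the same perimeter, so the claim for fixed perimeter
follows from~(ii) by domain monotonicity. The same argument applies to
triangles. \qed

\subsection{Proof of Theorem~\ref{thm:Hersch}: the inequalities}

We transplant the pair of a strip to $\Omega$ by means of the torsion function.
Write $r=r_\Omega$ and $\Lambda=\Lambda^B(r)>B$. Let $\varphi$ be the positive
even eigenfunction on $(-r,r)$ and $\eta=-\varphi'/\varphi$. Then $\eta(0)=0$ and
\begin{equation}\label{Riccati}
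 \eta'=\Lambda-B^2z^2+\eta^2\,.
\end{equation}
Equivalently,
$(\eta-\Lambda z)'=(\eta+\Lambda z)(\eta-\Lambda z)+(\Lambda^2-B^2)z^2$. It
follows that
\begin{equation}\label{eta}
 \eta(z)\ge\Lambda z\qquad\text{for }0\le z<r\,.
\end{equation}
Define the even analytic functions
\[
 f_\pm(z)=\tfrac12\varphi(z)^2\mp B\int_z^rs\,\varphi(s)^2\,ds\,.
\]
They satisfy $f_++f_-=\varphi^2$ and $f_\pm(r)=0$. By~\eqref{eta},
$f_\pm'=-(\eta\mp Bz)\varphi^2<0$ on $(0,r)$. Hence $f_\pm>0$ on $[0,r)$.

Now put $z(x)=\sqrt{r^2-2\tau(x)}\in[0,r)$ and $G_\pm=f_\pm\circ z$. Since
$f_\pm$ are analytic functions of $z^2$, the pair $G$ is a positive pair on
$\Omega$. On the dense set $\{z>0\}$, estimate~\eqref{Payne} and the equation for
$\tau$ give
\[
 |\nabla z|\le1\,,\qquad z\,\Delta z=1-|\nabla z|^2\,.
\]
For the pair $G$ we have $\alpha_\pm=-(\eta\mp Bz)\nabla z$. By \eqref{algebra},
\eqref{Riccati} and~\eqref{eta},
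\[
 M_\pm[G]=(\Lambda\mp B)\,|\nabla z|^2
 +\Big(\frac{\eta(z)}{z}\mp B\Big)\big(1-|\nabla z|^2\big)\ge\Lambda\mp B\,.
\]
By continuity, this inequality holds throughout $\Omega$.
Lemma~\ref{lem:Picone} with $p=2$ now gives $\lambda^B(\Omega)\ge\Lambda$.

The function $z$ is $1$-Lipschitz, vanishes at a maximum point of $\tau$ and
equals $r_\Omega$ on $\partial\Omega$. Therefore $r_\Omega\le R_\Omega$. With the
origin at the centre of a largest inscribed disc, we also have
$2|\Omega|=\int_{\partial\Omega}x\cdot\nu\ge R_\Omega P(\Omega)$. As $\Lambda^B$
is decreasing, \eqref{Hersch} follows.

\subsection{Proof of Theorem~\ref{thm:Hersch}: sharpness}

In the gauge $A=(-Bx_2,0)$, the trial function
$\cos\big(\frac{\pi x_1}{2L}\big)\varphi(x_2)$ shows that
\begin{equation}\label{strip}
 \lambda^B\big((-L,L)\times(-r,r)\big)\le\Lambda^B(r)+\frac{\pi^2}{4L^2}
\end{equation}
for all $L,r>0$. Fix $R>0$, and let $\Omega_\beta$ be the isosceles triangle with
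inradius $R$ and apex angle $\beta$. Then $2|\Omega_\beta|/P(\Omega_\beta)=R$.
Given $r<R$ and $L>0$, the triangle contains a copy of the rectangle
in~\eqref{strip} for all small $\beta$. Since $\Lambda^B$ is continuous,
\eqref{Hersch} and~\eqref{strip} imply
\[
 \lim_{\beta\to0}\lambda^B(\Omega_\beta)=\Lambda^B(R)\,.
\]
This proves that the second and third bounds are optimal. As $\Lambda^B$ is
strictly decreasing, \eqref{Hersch} also forces $r_{\Omega_\beta}\to R$. The
dilated triangles $(R/r_{\Omega_\beta})\,\Omega_\beta$ have $r_\Omega=R$ and
contain a copy of $\Omega_\beta$, so their eigenvalues tend to $\Lambda^B(R)$ as
well. Hence the first bound is optimal too. \qed

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item Is the square optimal among all quadrilaterals, and the regular $N$-gon
among all $N$-gons, for every constant field? For $B=0$ see~\cite{PS} and the
recent preprints~\cite{Wa,Li}. A general polygon has too few admissible
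half-planes for our argument, and we do not know whether Steiner symmetrisation
decreases $\lambda^B$.

\item Does $\lambda^B(\Omega)\le\Lambda^B(|\Omega|/P(\Omega))$ hold for convex
domains? This would be the upper counterpart of Theorem~\ref{thm:Hersch} and the
optimal form of the P\'olya-type bound of~\cite{KS} for $p=2$.

\item For which $p\ne2$ are the minimisers of $\lambda_p^B(\Omega)$ unique up to
a factor and free of zeros? Lemma~\ref{lem:Picone} holds for all $p\ge2$, but it
captures the magnetic energy exactly only for $p=2$. We do not claim that
Corollary~\ref{cor:p} is sharp for $p>2$.

\item Are the superlevel sets of $|u|$, or those of $F_\pm$, convex when $\Omega$
is convex?
\end{enumerate}

\end{document}
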